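\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{expl}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbf{N}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\cj}{\mathcal{J}}
\newcommand{\cu}{\mathcal{U}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\D}[1]{\textup{(D$_{#1}$)}}

\begin{document}

\title{Large sets in the dichotomy on Schreier sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

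\begin{abstract}
Judd proved that a hereditary family $\cf$ of finite subsets of $\N$
either contains a copy of the Schreier set $\cs_\alpha$ or, once
restricted to some infinite set $M$, can be spread into $\cs_\alpha$.
We determine how large $M$ can be. For infinite $\alpha$ one can have
$\cf[M]\subseteq\cs_\alpha$ with $|M\cap[1,n]|$ exceeding any given
$o(n)$ function infinitely often. Positive upper density is
impossible, and for finite $\alpha\geq1$ exactly one level of the
hierarchy is lost. We also characterize the ideals outside which $M$
can be chosen for all infinite $\alpha$. The Borel ones are those
which extend, on every positive set, to a proper $F_\sigma$ ideal. As
an application, there is no tall Borel Ramsey ideal.
\end{abstract}

\maketitle

\section{Introduction}

The Schreier sets $\cs_\alpha$ $(\alpha<\omega_1)$ of Alspach and
Argyros~\cite{aa} are the usual scale for measuring families of finite
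subsets of $\N$ in Banach space theory. Judd~\cite{j} showed that every
hereditary family $\cf$ can be compared with every level of this
scale. Inside any infinite set there is an infinite $M$ such that
either $\cs_\alpha(M)\subseteq\cf$, or $\cf[M](N)\subseteq\cs_\alpha$
for some infinite $N$. Gasparis~\cite{g} removed $N$ and replaced
$\cs_\alpha$ by an arbitrary hereditary family $\cg$, obtaining
$\cg[M]\subseteq\cf$ or $\cf[M]\subseteq\cg$. Farmaki~\cite{fa} gave
versions in which an ordinal index decides between the alternatives.

These results give no control on the size of $M$. An example
in~\cite{j} shows that some restriction of $\cf$ is needed, and we ask
how much of $\N$ has to be discarded. Our first answer is the
following; the notation is explained in Section~\ref{sec:prelims}.
Recall that $1+\alpha=\alpha$ for infinite $\alpha$.

\begin{thm}\label{mainthm}
Let $\alpha<\omega_1$, let $\cf\subseteq[\N]^{<\omega}$ be hereditary,
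let $\bar M=(\bar m_i)\in[\N]$, and let $h:\N\to\N$ satisfy
$h(n)/n\to0$. Then either $\cs_\alpha(M)\subseteq\cf$ for some
$M\in[\bar M]$, or there is $M\in[\bar M]$ such that
\[
\cf[M]\subseteq\cs_{1+\alpha}\quad\text{and}\quad
|M\cap\{\bar m_1,\dots,\bar m_n\}|\geq h(n)\text{ for infinitely many }n.
\]
In the second case $M$ is a union of finite blocks $A_1<A_2<\cdots$
such that each member of $\cf[M]$ meeting every block at most once
belongs to $\cs_\alpha$.
\end{thm}

Taking one point from each block recovers Judd's theorem. For
$\alpha\geq1$ Theorem~\ref{mainthm} is optimal in three respects. One
cannot ask for positive upper density. For no $h\to\infty$ can one
replace ``infinitely many $n$'' by ``all large $n$''. For no
$h\to\infty$ can one replace $1+\alpha$ by $\alpha$ when $\alpha$ is
finite. Bounds valid for infinitely many $n$ go back to Erd\H{o}s and
Galvin~\cite{eg}, who obtained them, with the slow growth of finite
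Ramsey theory, for sets using few colors in a coloring of $[\N]^r$.

We then consider general notions of largeness. Say that a coideal
$\ch$ on $\N$ has property \D{\alpha} if, for every hereditary $\cf$
and every $X\in\ch$,
\begin{itemize}
\item either $\cs_\alpha(M)\subseteq\cf$ for some $M\in[X]$,
\item or $\cf[M](N)\subseteq\cs_\alpha$ for some $M\in\ch\cap[X]$ and
$N\in[\N]$.
\end{itemize}
Judd's theorem says that $[\N]$ has \D{\alpha} for all $\alpha$.
Theorem~\ref{bigthm} characterizes the coideals which have \D{\alpha}
for all infinite $\alpha$, and those which have it for all $\alpha$.
For Borel ideals the answer takes a simple form.

\begin{thm}\label{borelthm}
Let $\ci$ be a Borel ideal on $\N$ and let $\ch=\ci^+$.
\begin{enumerate}
\item[(a)] The following are equivalent.
\begin{enumerate}
\item[(i)] $\ch$ has \D{\alpha} for every infinite $\alpha<\omega_1$.
\item[(ii)] $\ch$ has \D{\alpha} for some infinite successor $\alpha$.
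\item[(iii)] Every bounded real sequence indexed by a set in $\ch$ has
a convergent subsequence indexed by a set in $\ch$.
\item[(iv)] For every $X\in\ch$ there is an $F_\sigma$ ideal
$\cj\supseteq\ci$ with $X\notin\cj$.
\end{enumerate}
\item[(b)] $\ch$ has \D{\alpha} for every $\alpha<\omega_1$ if and
only if it has \D{\alpha} for some finite $\alpha\geq1$, if and only
if $\ci$ is nowhere tall.
\end{enumerate}
\end{thm}

For instance, if $\alpha$ is infinite and $X=\N$, the set $M$ of the
second alternative can be required to satisfy
$\sum_{m\in M}1/m=\infty$, or to contain arbitrarily long arithmetic
progressions. Filip\'ow, Mro\.zek, Rec{\l}aw and Szuca~\cite{fmrs}
proved the equivalence of (iii) and (iv) for analytic P-ideals. For
Borel ideals the implication from (iii) to (iv) answers a question of
Hru\v{s}\'ak~\cite{h17}. Our proof also shows that there is no tall
Borel Ramsey ideal, which answers Question~6.1 of Hru\v{s}\'ak,
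Meza-Alc\'antara, Th\"ummel and Uzc\'ategui~\cite{hmtu}; see~\cite{cdu}
and~\cite{pg} for recent work on it.

Section~\ref{sec:prelims} collects notation and facts about ranks. In
Section~\ref{sec:stab} we introduce the Stability property, on which
the proofs rest, and analyze it for Borel ideals.
Section~\ref{sec:main} contains the proofs of the theorems above and
the examples showing optimality. The questions on ideals are treated
in Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelims}

Our notation follows~\cite{j}. Subsets of $\N=\{1,2,\dots\}$ are listed
in increasing order. The infinite, finite and $k$-element subsets of
$M$ form $[M]$, $[M]^{<\omega}$ and $[M]^k$. We write $E<F$ when every
element of $E$ is less than every element of $F$, and use $E<x$ and
$n\leq E$ similarly. We write $A\subseteq^*B$ when $A\setminus B$ is
finite.

A family $\cf\subseteq[\N]^{<\omega}$ is \emph{hereditary} if it is
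nonempty and closed under taking subsets. It is \emph{spreading} if it
is closed under increasing the elements of its members while keeping
their order. It is \emph{regular} if it is hereditary, spreading and
closed in $2^{\N}$. For $M,N=(n_i)\in[\N]$ put
\[
\cf[M]=\cf\cap[M]^{<\omega},\qquad n_E=\{n_i:i\in E\},\qquad
\cf(N)=\{n_E:E\in\cf\}.
\]
We let $\cg\circ\ck$ consist of the unions $E_1\cup\dots\cup E_k$
$(k\geq0)$ of nonempty sets $E_1<\dots<E_k$ in $\ck$ with
$\{\min E_i:i\leq k\}\in\cg$.

\begin{defn}[The Schreier sets \cite{aa}]
Put $\cs_0=\{E:|E|\leq1\}$, $\cs_1=\{E:|E|\leq E\}$ and
$\cs_{\alpha+1}=\cs_1\circ\cs_\alpha$. For each countable limit
$\alpha$ fix $\alpha_n\nearrow\alpha$ and put
$\cs_\alpha=\bigcup_n\{E\in\cs_{\alpha_n}:n\leq E\}$. These families
are regular.
\end{defn}

\begin{defn}[Rank]
Let $T$ be a nonempty family of finite sets closed under initial
segments. Suppose that no infinite set has all its finite initial
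segments in $T$; for hereditary $T$ this means that $T$ is closed. Put
\[
\rho_T(s)=\sup\{\rho_T(s\cup\{x\})+1:s<x,\ s\cup\{x\}\in T\},\qquad
\rho(T)=\rho_T(\emptyset).
\]
Otherwise put $\rho(T)=\infty$. Rank is monotone under inclusion, and
the rank of a finite union is the largest of the ranks.
\end{defn}

The next lemma consists of standard facts (compare~\cite{otw}). We
include proofs of the forms we use.

\begin{lem}\label{l:rank}
Let $\cg$ be regular and $\cf$ hereditary.
\begin{enumerate}
\item[(i)] If $L\in[M]$ then $\cg(L)\subseteq\cg(M)\subseteq\cg[M]$,
and all three have rank $\rho(\cg)$.
\item[(ii)] $\cf(N)\subseteq\cg$ for some $N\in[\N]$ if and only if
$\rho(\cf)\leq\rho(\cg)$.
\item[(iii)] If $\ck$ is hereditary and closed, then $\cg\circ\ck$ is
hereditary and $\rho(\cg\circ\ck)\leq\rho(\ck)\cdot\rho(\cg)$.
\item[(iv)] Let $\ck_1,\ck_2,\dots$ be hereditary and closed, with
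$\rho(\ck_i[(n,\infty)])\geq\zeta>0$ for all $i,n$. Suppose that $\cf$
contains every union of nonempty sets $E_1<\dots<E_k$ with
$E_i\in\ck_i$ and $\{\min E_i:i\leq k\}\in\cg$. Then
$\rho(\cf)\geq\zeta\cdot\rho(\cg)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) and the necessity in (ii) follow from spreading and the
equality $\rho(\cf(N))=\rho(\cf)$. Translating extensions of $u$ to
the right shows that
\begin{equation}\label{e:spread}
\rho_\cg(u)>\eta\ \Longrightarrow\ u\cup\{x\}\in\cg\text{ and }
\rho_\cg(u\cup\{x\})\geq\eta\text{ for all large }x.
\end{equation}
So if $\rho(\cf)\leq\rho(\cg)$ we may choose $n_1<n_2<\cdots$
recursively such that $n_E\in\cg$ and $\rho_\cg(n_E)\geq\rho_\cf(E)$
for each of the finitely many $E\in\cf$ with $\max E=k$. This
proves~(ii).

In (iii), heredity is clear. Split a nonempty $E\in\cg\circ\ck$
greedily, removing each time the longest initial segment which lies in
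$\ck$. Compared with any other decomposition, this one has no more
pieces, and its $i$th piece starts no earlier. Hence its set $u$ of
minima belongs to $\cg$. If $E'$ is the last piece, the ordinal
$\rho(\ck)\cdot\rho_\cg(u)+\rho_\ck(E')$ is less than
$\rho(\ck)\cdot\rho(\cg)$, and it decreases when a point is appended
to $E$.

For (iv) we may assume that $\cf$ is closed. We show by induction on
$\eta$ that $\rho_\cf(E)\geq\zeta\cdot\eta$ whenever $E$ is such a
union of $k\geq0$ sets and its set $u$ of minima has
$\rho_\cg(u)\geq\eta$. Only the successor step needs proof. If
$\rho_\cg(u)\geq\eta+1$, then by \eqref{e:spread} there is $n>E$ such
that $\rho_\cf(E\cup E')\geq\zeta\cdot\eta$ for every nonempty $E'$ in
$\ck'=\ck_{k+1}[(n,\infty)]$. Induction on $\rho_{\ck'}(E')$ gives
$\rho_\cf(E\cup E')\geq\zeta\cdot\eta+\rho_{\ck'}(E')$ for all
$E'\in\ck'$. Take $E'=\emptyset$.
\end{proof}

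In particular $\rho(\cs_\alpha)=\omega^\alpha$, by induction. Call
$\cf$ \emph{$\alpha$-small} if every infinite set has an infinite
subset $L$ with $\rho(\cf[L])<\omega^\alpha$. By (i) such a family
contains no $\cs_\alpha(M)$. By (ii) the second alternative in
\D{\alpha} says that $\rho(\cf[M])\leq\omega^\alpha$.

\begin{defn}[Ideals and blocks]
Ideals on $\N$ are proper and contain the finite sets. The
\emph{coideal} of an ideal $\ci$ is
$\ci^+=\mathcal P(\N)\setminus\ci$. The ideal is \emph{tall} if every
infinite set has an infinite subset in $\ci$. It is \emph{nowhere
tall} if every $X\in\ci^+$ has an infinite subset $L$ with
$[L]\subseteq\ci^+$. Ultrafilters are nonprincipal. Every member of a
coideal $\ch$ belongs to an ultrafilter contained in $\ch$. A
\emph{pseudo-intersection} of a family $\ca$ is an infinite $M$ with
$M\subseteq^*A$ for all $A\in\ca$.

A \emph{block sequence} is a sequence $A_1<A_2<\cdots$ of nonempty
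finite sets. A \emph{transversal} is a subset of $\bigcup_kA_k$ which
meets each block at most once. The block sequence is \emph{adapted} to
a family of sets $(X_s)_{s\in[\N]^{<\omega}}$ if $x\in X_s$ whenever
$s<x$ and $s\cup\{x\}$ is a transversal. A coideal $\ch$ has property
(Q) if every block sequence with union in $\ch$ has a transversal in
$\ch$.
\end{defn}

The following parity argument is familiar from the theory of P-points.

\begin{lem}\label{l:blocks}
If $M\in\ch$ is a pseudo-intersection of
$(X_s)_{s\in[\N]^{<\omega}}$, then some block sequence adapted to
$(X_s)$ has its union in $\ch\cap[M]$.
\end{lem}

\begin{proof}
Choose $n_1<n_2<\cdots$ such that $M\cap(n_k,n_{k+1}]\neq\emptyset$
and $M\setminus[1,n_{k+1}]\subseteq X_s$ for all $s\subseteq[1,n_k]$.
Among the sets $M\cap(n_k,n_{k+1}]$ with $k\geq2$, those with even $k$
form an adapted block sequence, and so do those with odd $k$. One of
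the two unions is in $\ch$.
\end{proof}

\section{The Stability property}\label{sec:stab}

A \emph{front}~\cite{nw,to} is a family $\cb$ of nonempty finite sets
such that every infinite subset of $\N$ has exactly one initial
segment in $\cb$. Its \emph{tree} $T$, consisting of the initial
segments of members of $\cb$, has countable rank. The set
$T\setminus\cb$ consists of the finite sets with no initial segment in
$\cb$. If $s\in T\setminus\cb$ then $s\cup\{x\}\in T$ for all $x>s$.

Let $c:\cb\to\{0,1\}$ be a coloring. As in the ultrafilter proof of
Ramsey's theorem, an ultrafilter $\cu$ extends $c$ to a function
$c_\cu:T\to\{0,1\}$ by the recursion
\[
c_\cu(s)=\lim_{x\to\cu}c_\cu(s\cup\{x\})\qquad(s\in T\setminus\cb).
\]
The functions $c_\cu$ with $M\in\cu$ are the \emph{types} of $M$.

\begin{defn}[The Stability property, (St)]
An infinite set is \emph{$c$-stable} if it has only one type. A
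coideal $\ch$ has property (St) if, for every coloring $c$ of a front,
every member of $\ch$ has a $c$-stable subset in $\ch$.
\end{defn}

For an extension $\tau:T\to\{0,1\}$ of $c$ put
$X_s^\tau=\{x>s:\tau(s\cup\{x\})=\tau(s)\}$ if $s\in T\setminus\cb$,
and $X_s^\tau=\N$ for all other finite $s$. Induction on $\rho_T(s)$
shows that $\tau=c_\cu$ exactly when all the $X_s^\tau$ belong to
$\cu$. Hence $M$ is $c$-stable with type $\tau$ exactly when it is a
pseudo-intersection of the $X_s^\tau$. Moreover,
\begin{equation}\label{e:hom}
\text{for blocks adapted to $(X^\tau_s)$, every transversal $s\in\cb$
has $c(s)=\tau(\emptyset)$.}
\end{equation}

We compare (St) with two other notions. An infinite set $M$ is
\emph{cohesive} for a family $\ca$ if for each $A\in\ca$ either
$M\subseteq^*A$ or $M\cap A$ is finite. A coideal $\ch$ has property
(BW) if, for every countable $\ca$, every member of $\ch$ has a subset
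in $\ch$ which is cohesive for $\ca$. This is condition (iii) of
Theorem~\ref{borelthm}: use the sets $\{n:x_n<q\}$, $q$ rational, in
one direction, and embed $2^{\N}$ in the line in the other. An
ultrafilter is \emph{good for $\ch$} if each of its countable
subfamilies has a pseudo-intersection in $\ch$.

\begin{prop}\label{p:stab}
Let $\ci$ be an ideal and $\ch=\ci^+$. Each of the following
statements implies the next. If $\ci$ is Borel, all four are
equivalent.
\begin{enumerate}
\item[(a)] For every $X\in\ch$ there is an $F_\sigma$ ideal
$\cj\supseteq\ci$ with $X\notin\cj$.
\item[(b)] Every $X\in\ch$ belongs to an ultrafilter which is good for
$\ch$.
\item[(c)] $\ch$ has \textup{(St)}.
\item[(d)] $\ch$ has \textup{(BW)}.
\end{enumerate}
\end{prop}

The main step is the next lemma. If it failed, we could code trees by
subsets of $\N$ in such a way that the well-founded trees are exactly
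those whose codes lie in $\ci$. We write $[u]$ for the set of elements
of $\N^{\N}$ extending a finite sequence $u$.

\begin{lem}\label{l:key}
If $\ci$ is Borel and $\ch=\ci^+$ has \textup{(BW)}, then every
$X\in\ch$ belongs to an ultrafilter which is good for $\ch$.
\end{lem}

\begin{proof}
Suppose that no ultrafilter containing $X$ is good for $\ch$.

\emph{Step 1.} We find sets $A_u\subseteq\N$ and integers $n_u$, for
nonempty $u\in\N^{<\N}$, and a continuous map $b\mapsto M_b$ from
$\N^{\N}$ into $\ch$, such that
\begin{enumerate}
\item[(1)] for each $u\in\N^{<\N}$, the sequence $(A_{u\cat i})_i$ is
decreasing and has no pseudo-intersection in $\ch$;
\item[(2)] $M_b\setminus[1,n_u]\subseteq A_u$ whenever $b\in[u]$ and
$u\neq\emptyset$.
\end{enumerate}

Since $\ch\cap[X]$ is a nonempty Borel set, there is a continuous
surjection $z\mapsto M(z)$ from $\N^{\N}$ onto it. Call
$W\subseteq\N^{\N}$ \emph{big} if for every countable $\ca$ there is
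$z\in W$ with $M(z)$ cohesive for $\ca$. The whole space is big by
(BW). If a countable union is big then so is one of its terms, because
countably many countable families can be merged into one.

Let $W$ be big and put $W(A)=\{z\in W:M(z)\subseteq^*A\}$. Then
\[
W(A\cup B)\subseteq W(A)\cup W(B)\cup
\{z:M(z)\text{ is not cohesive for }\{A\}\},
\]
and the last set is not big. It follows that the sets $A$ for which
$W(A)$ is big form a coideal containing $X$. This coideal includes an
ultrafilter containing $X$, which is not good for $\ch$. Hence there
are $A_1\supseteq A_2\supseteq\cdots$, with no pseudo-intersection in
$\ch$, such that every $W(A_i)$ is big.

We now build big closed sets $W_u$, starting with
$W_\emptyset=\N^{\N}$. Given $W_u$, let $(A_{u\cat i})_i$ be the
sequence just obtained for $W=W_u$. The set $W_u(A_{u\cat i})$ is the
union of the countably many closed sets
\[
\{z\in W_u\cap[v]:M(z)\setminus[1,n]\subseteq A_{u\cat i}\}
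\qquad(n\in\N,\ |v|=|u|+1).
\]
Let $W_{u\cat i}$ be one of them which is big, and let $n_{u\cat i}$
be the corresponding $n$. For $b\in\N^{\N}$ the intersection
$\bigcap_kW_{b|k}$ is a single point $z_b$, which depends continuously
on $b$. Put $M_b=M(z_b)$. Then (1) and (2) hold.

\emph{Step 2.} We find finite sets $a_t$ and sequences
$e(t)\in\N^{<\N}$, for $t\in\N^{<\N}$, such that
\begin{enumerate}
\item[(3)] $\bigcup_ka_{\beta|k}\in\ch$ for every $\beta\in\N^{\N}$;
\item[(4)] $a_v\subseteq a_t\cup A_{e(t)\cat i}$ whenever $v$ extends
$t\cat i$.
\end{enumerate}

For each $b$ the family $\{D\subseteq\N:D\cap M_b\in\ci\}$ is a Borel
ideal. It is meager, since otherwise the topological zero-one law
would make it comeager, and it would contain a set together with its
complement. By the Kuratowski--Ulam theorem~\cite[8.41]{ke} there are
dense open sets $G_k\subseteq\N^{\N}\times2^{\N}$ such that
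$D\cap M_b\in\ch$ for all $(b,D)\in\bigcap_kG_k$.

We define basic open sets
\[
V_t=\{(b,D):b\in[e(t)],\ D\cap[1,m_t]=d_t\},\qquad d_t\subseteq[1,m_t],
\]
starting with $e(\emptyset)=\emptyset$, $m_\emptyset=0$ and
$d_\emptyset=\emptyset$. Given $V_t$ and $i$, let $u=e(t)\cat i$ and
fix $n>\max(m_t,n_u)$. Choose $V_{t\cat i}$, with $m_{t\cat i}\geq n$,
inside the nonempty open set
\[
G_{|t|+1}\cap\{(b,D):b\in[u],\ D\cap[1,n]=d_t\}.
\]
Lengthening $e(t\cat i)$ if necessary, we may assume that
$M_b\cap[1,m_{t\cat i}]$ is the same for all $b\in[e(t\cat i)]$. We
can therefore define
\[
a_t=M_b\cap D\cap[1,m_t]\qquad\text{for any }(b,D)\in V_t.
\]

For $\beta\in\N^{\N}$ the intersection $\bigcap_kV_{\beta|k}$ is a
single point $(b,D)\in\bigcap_kG_k$, and
$\bigcup_ka_{\beta|k}=M_b\cap D$. This gives (3). Suppose next that
$v$ extends $t\cat i$, let $u$ and $n$ be as above, and take
$(b,D)\in V_v$. Since $D$ misses $(m_t,n]$, the points of
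$a_v\setminus a_t$ lie in $M_b$ and exceed $n_u$. As $b\in[u]$, they
belong to $A_u$ by (2). This gives (4).

\emph{Step 3.} For a tree $\Gamma\subseteq\N^{<\N}$ put
$X_\Gamma=\bigcup_{t\in\Gamma}a_t$. If $\Gamma$ has an infinite
branch, then $X_\Gamma\in\ch$ by (3). We claim that $X_\Gamma\in\ci$
if $\Gamma$ is well-founded.

Suppose not, and put
$C_t=\bigcup\{a_v:v\in\Gamma,\ v\text{ extends }t\}$, so that
$C_\emptyset=X_\Gamma$ and $C_t=\emptyset$ for $t\notin\Gamma$. By
(BW) there is $M\subseteq X_\Gamma$ in $\ch$ which is cohesive for the
sets $C_t$. As $\Gamma$ is well-founded, there is $t\in\Gamma$ such
that $M\subseteq^*C_t$ while $M\cap C_{t\cat i}$ is finite for every
$i$. By (1) and (4), for each $j$,
\[
C_t\subseteq a_t\cup\bigcup_{i<j}C_{t\cat i}\cup A_{e(t)\cat j}.
\]
Thus $M\subseteq^*A_{e(t)\cat j}$ for all $j$, contrary to (1). This
proves the claim.

The map $\Gamma\mapsto X_\Gamma$ is Borel. So the set of well-founded
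trees is Borel, which is false~\cite[27.1]{ke}.
\end{proof}

The next lemma is a covering argument of Hurewicz type, as
in~\cite{so}. Meza-Alc\'antara~\cite[Theorem~3.2.7]{me} proved the
closely related result that a Borel ideal contained in a P$^+$-ideal
is contained in an $F_\sigma$ ideal.

\begin{lem}\label{l:cover}
If $\ci$ is Borel and $\cu$ is good for $\ci^+$, then $\ci$ is
contained in an $F_\sigma$ ideal disjoint from $\cu$.
\end{lem}

\begin{proof}
Call a subset of $\mathcal P(\N)$ \emph{negligible} if it is covered by
countably many compact families which are closed under subsets and
disjoint from $\cu$. The ideal generated by such a cover of $\ci$ is
$F_\sigma$ and disjoint from $\cu$. So it suffices to show that $\ci$
is negligible.

Suppose it is not. Let $\varphi:\N^{\N}\to\ci$ be a continuous
surjection. Remove from $\N^{\N}$ all the sets $[u]$ with negligible
image, leaving a nonempty closed set $P$. If $[u]$ meets $P$, then
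$\varphi(P\cap[u])$ is not negligible. The subsets of members of its
closure form a compact family, which must therefore contain some
$X_u\in\cu$. By continuity, for each $n$ there is a proper extension
$u'$ of $u$ such that $[u']$ meets $P$ and
$\varphi(z)\supseteq X_u\cap[1,n]$ for all $z\in[u']$.

Let $M\in\ci^+$ be a pseudo-intersection of the $X_u$. Put
$u_0=u_1=\emptyset$ and choose $n_0$ with
$M\setminus[1,n_0]\subseteq X_{u_0}$. Given $u_k$, $u_{k+1}$ and
$n_k$, choose $n_{k+1}>n_k$ with
$M\setminus[1,n_{k+1}]\subseteq X_{u_{k+1}}$, and let $u_{k+2}$ be the
extension $u'$ for $u=u_k$ and $n=n_{k+1}$. Put $z_0=\bigcup_ku_{2k}$
and $z_1=\bigcup_ku_{2k+1}$. Then $M\cap(n_k,n_{k+1}]$ is contained in
$\varphi(z_0)$ for even $k$ and in $\varphi(z_1)$ for odd $k$. Hence
$M\in\ci$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:stab}]
(a)$\Rightarrow$(b). Write $\cj$ as an increasing union of compact
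sets $K_n$, and take an ultrafilter $\cu\ni X$ disjoint from $\cj$.
Let $X_1\supseteq X_2\supseteq\cdots$ belong to $\cu$. No member of
$K_n$ contains $X_n$, so by compactness some finite $a_n\subseteq X_n$
is contained in no member of $K_n$. Then $\bigcup_na_n$ is a
pseudo-intersection of the $X_n$ which is not in $\cj$.

(b)$\Rightarrow$(c). Let $\cu\ni X$ be good for $\ch$ and let
$\tau=c_\cu$. If $M\in\ch$ is a pseudo-intersection of $X$ and the
$X_s^\tau$, then $M\cap X\in\ch$ is $c$-stable.

(c)$\Rightarrow$(d). Given $\ca=\{A_m:m\in\N\}$, color the front
$[\N]^2$ by putting $c(\{m,x\})=1$, for $m<x$, exactly when
$x\in A_m$. Every $c$-stable set is cohesive for $\ca$.

For Borel $\ci$, Lemmas~\ref{l:key} and~\ref{l:cover} give
(d)$\Rightarrow$(a).
\end{proof}

\section{The Main Result}\label{sec:main}

We begin with a statement for arbitrary coideals. Say that $\ch$ is
\emph{Nash-Williams} if for every coloring $c$ of a front $\cb$ and
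every $X\in\ch$ there is $M\in\ch\cap[X]$ such that $c$ is constant on
$\cb[M]$.

\begin{thm}\label{bigthm}
Let $\ch$ be a coideal.
\begin{enumerate}
\item[(a)] Suppose that $\ch$ has \textup{(St)}. Let $X\in\ch$, and let
$\cf,\cg$ be hereditary with $\cf\cap\cg$ closed. Then there is a
block sequence with union $M\in\ch\cap[X]$ such that either every
transversal in $\cg$ belongs to $\cf$, or every transversal in $\cf$
belongs to $\cg$. When $\cg=\cs_\alpha$, the first case gives
$\cs_\alpha(L)\subseteq\cf$ for every infinite transversal $L$, and
the second gives $\cf[M](N)\subseteq\cs_{1+\alpha}$ for some
$N\in[\N]$.
\item[(b)] $\ch$ has \D{\alpha} for all infinite $\alpha<\omega_1$ if
and only if it has \textup{(St)}.
\item[(c)] $\ch$ has \D{\alpha} for all $\alpha<\omega_1$ if and only
if it has \textup{(St)} and \textup{(Q)}, if and only if it is
Nash-Williams.
\end{enumerate}
\end{thm}

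Part (a) contains the theorem of Gasparis. Indeed, apply it with
$\ch=[\N]$ to $\cf[X]$ and $\cg[X]$, and pass to an infinite
transversal. If their intersection is not closed, then $X$ has an
infinite subset all of whose finite subsets lie in both families, and
there is nothing to prove.

\begin{lem}\label{l:compare}
Let $\cf,\cg$ be hereditary with $\cf\cap\cg$ closed. There is a
coloring $c$ of a front $\cb$ with the following property. If $c$ is
constant on those members of $\cb$ which are transversals of a given
block sequence, then either every transversal in $\cg$ belongs to
$\cf$, or every transversal in $\cf$ belongs to $\cg$.
\end{lem}

\begin{proof}
The finite sets $s\notin\cf\cap\cg$ with
$s\setminus\{\max s\}\in\cf\cap\cg$ form a front $\cb$. Put $c(s)=1$
exactly when $s\in\cf$. A transversal in $\cg\setminus\cf$ has an
initial segment in $\cb$ of color $0$. A transversal in
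$\cf\setminus\cg$ has one of color $1$. So they cannot both exist.
\end{proof}

The converse statements depend on two constructions. The first turns a
coloring of a front into a hereditary family whose rank detects the
number of types.

\begin{prop}\label{p:converse}
Let $c$ be a coloring of a front $\cb$ with tree $T$, and put
$\xi=\rho(T)$. Let $2\leq\gamma<\omega_1$ satisfy
$(\xi+1)\cdot\omega^\gamma=\omega^\gamma$. If $\ch$ has \D{\gamma+1},
then every $X\in\ch$ has a $c$-stable subset in $\ch$.
\end{prop}

\begin{proof}
For $s\in T\setminus\cb$ and $\varepsilon\in\{0,1\}$, call a set $E$
\emph{$(s,\varepsilon)$-homogeneous} if $s<E$ and
$c(s\cup t)=\varepsilon$ whenever $t\subseteq E$ and $s\cup t\in\cb$.
Given an ultrafilter $\cu$ and $Y\in\cu$, put $\tau=c_\cu$ and choose
$L=(l_j)\in[Y]$ with $l_{j+1}\in X_s^\tau$ for all
$s\subseteq[1,l_j]$. Then
\begin{equation}\label{e:generic}
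L\setminus[1,l]\text{ is $(s,c_\cu(s))$-homogeneous whenever
$s\in T\setminus\cb$ and $s<l\in L$.}
\end{equation}

Let $\cf$ consist of the unions of nonempty sets $E_1<\dots<E_k$ in
$\cs_\gamma$ such that $\{\min E_i:i\leq k\}\in\cs_\gamma$ and the
following holds: for all $i<j$ there are $s$ and $\varepsilon$ for
which $E_i$ is $(s,\varepsilon)$-homogeneous and $E_j$ is
$(s,1-\varepsilon)$-homogeneous. This family is hereditary.

\emph{The family $\cf$ is $(\gamma+1)$-small.} Let $\ck$ consist of
$\emptyset$ and the nonempty finite sets $E$ for which there is
$s\in T\setminus\cb$, $s<E$, such that no
$t\subseteq E\setminus\{\min E\}$ has $s\cup t\in\cb$. This family is
hereditary and contains the singletons. If $\{x\}\cup E'\in\ck$ and
$x<E'$, then $s\cup E'\in T$ for one of the finitely many $s<x$. Hence
$\rho(\ck)\leq\xi+1$, and $\rho(\cs_\gamma\circ\ck)\leq\omega^\gamma$
by Lemma~\ref{l:rank}(iii).

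Every infinite set contains a set $L$ satisfying \eqref{e:generic} for
some $\cu$. Let $E=E_1\cup\dots\cup E_k\in\cf[L]$, decomposed as
above. Let $i<j$, with witness $s$. One of $E_i,E_j$ is
$(s,1-c_\cu(s))$-homogeneous. With its minimum removed it is also
$(s,c_\cu(s))$-homogeneous, so it belongs to $\ck$. Thus all the $E_i$,
with at most one exception, lie in $\ck$. The exception lies in
$\cs_\gamma\subseteq\cs_\gamma\circ\ck$. So $E$ is a union of at most
three successive members of $\cs_\gamma\circ\ck$, and
Lemma~\ref{l:rank}(iii) gives
$\rho(\cf[L])\leq\omega^\gamma\cdot3<\omega^{\gamma+1}$.

By \D{\gamma+1} there is now $M\in\ch\cap[X]$ with
$\rho(\cf[M])\leq\omega^{\gamma+1}$.

\emph{The set $M$ has finitely many types.} Otherwise, by compactness
of $\{0,1\}^T$, there are ultrafilters $\cu_j\ni M$ whose types
converge to some $\tau$ and are all different from $\tau$. Choose
$s_j\in T\setminus\cb$ with $c_{\cu_j}(s_j)\neq\tau(s_j)$. Passing to a
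subsequence, we may assume that $c_{\cu_j}(s_i)=\tau(s_i)$ for $i<j$.
By \eqref{e:generic} there is $L_j\in[M]$ which is
$(s_i,c_{\cu_j}(s_i))$-homogeneous for every $i\leq j$. Then $\cf[M]$
contains every union of nonempty sets $E_1<\dots<E_k$ with
$E_j\in\cs_\gamma[L_j]$ and with set of minima in $\cs_\gamma$; the
witness for $i<j$ is $s_i$. Lemma~\ref{l:rank}(iv) gives
$\rho(\cf[M])\geq\omega^\gamma\cdot\omega^\gamma>\omega^{\gamma+1}$, a
contradiction.

Finally, take $M'\in\ch\cap[M]$ with as few types as possible. Suppose
that it has more than one, and let $s\in T$ have least rank among the
sets on which two of its types differ. Then $s\notin\cb$, and for
$x>s$ the value $d(x)=c_\cu(s\cup\{x\})$ is the same for all
$\cu\ni M'$. One of the sets $\{x\in M':x>s,\ d(x)=\varepsilon\}$
belongs to $\ch$. All its types take the value $\varepsilon$ at $s$,
so it has fewer types than $M'$, a contradiction. Thus $M'$ is
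$c$-stable.
\end{proof}

The second construction deals with finite $\alpha$.

\begin{lem}\label{l:finite}
Let $1\leq\alpha<\omega$. Let $\ck$ be hereditary and closed, and
suppose that every infinite set has an infinite subset $L$ with
$\rho(\ck[L])\leq2$. Then there is an $\alpha$-small hereditary family
$\cf$ such that, whenever $\rho(\cf[M])\leq\omega^\alpha$, the members
of $\ck[M\setminus[1,n]]$ have bounded size for some $n$.
\end{lem}

\begin{proof}
Let $\cg$ consist of $\emptyset$ and the nonempty $u$ with
$u\setminus\{\min u\}\in\cs_{\alpha-1}$. It is regular, of rank
$\omega^{\alpha-1}+1$. Put $\cf=\cg\circ\ck$. For $L$ as in the
hypothesis, Lemma~\ref{l:rank}(iii) gives
$\rho(\cf[L])\leq2\cdot(\omega^{\alpha-1}+1)<\omega^\alpha$. If every
tail of $M$ contains arbitrarily large members of $\ck$, then
Lemma~\ref{l:rank}(iv) gives
$\rho(\cf[M])\geq\omega\cdot(\omega^{\alpha-1}+1)>\omega^\alpha$.
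\end{proof}

\begin{cor}\label{c:finite}
If $\ch$ has \D{\alpha} for some finite $\alpha\geq1$, then it has
\textup{(Q)} and \textup{(BW)}.
\end{cor}

\begin{proof}
Given a block sequence with union $X\in\ch$, apply
Lemma~\ref{l:finite} to the family of all subsets of single blocks. We
obtain $M\in\ch\cap[X]$ which meets the blocks in sets of bounded
size. It is a finite union of transversals, and one of these is in
$\ch$.

For (BW), let $X\in\ch$ and $f:\N\to2^{\N}$. We need a subset of $X$
in $\ch$ along which $f$ converges. Let $\ck$ consist of $\emptyset$
and the sets $\{x\}\cup E$, $x<E$, such that the restrictions
$f(y)|_{[1,x]}$, $y\in E$, are distinct. This family is hereditary and
closed. Every infinite set contains a sequence $L=(l_j)$ such that,
for each $j$, all the $f(l_i)$ with $i>j$ agree on $[1,l_j]$. For such
$L$ we have $\rho(\ck[L])\leq2$. If $f$ has infinitely many cluster
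points along $M$, then every tail of $M$ contains arbitrarily large
members of $\ck$. So Lemma~\ref{l:finite} gives $M\in\ch\cap[X]$ along
which $f$ has finitely many cluster points. This $M$ is a finite union
of sets along which $f$ converges, and one of these is in $\ch$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bigthm}]
(a) Take the coloring $c$ of Lemma~\ref{l:compare} and a $c$-stable
subset of $X$ in $\ch$. Lemma~\ref{l:blocks} and \eqref{e:hom} provide
the block sequence. Now let $\cg=\cs_\alpha$. In the first case
$\cs_\alpha(L)\subseteq\cs_\alpha[L]\subseteq\cf$ for every infinite
transversal $L$. In the second case let $\ck$ be the family of subsets
of single blocks, so that $\rho(\ck)\leq\omega$. If $E\in\cf[M]$, the
first points of $E$ in the blocks which it meets form a transversal in
$\cf$, and hence a member of $\cs_\alpha$. Thus
$\cf[M]\subseteq\cs_\alpha\circ\ck$, and
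$\rho(\cf[M])\leq\omega\cdot\omega^\alpha=\omega^{1+\alpha}$.
Lemma~\ref{l:rank}(ii) provides $N$.

(b) Sufficiency is contained in (a). For necessity apply
Proposition~\ref{p:converse} with $\gamma=(\xi+1)\cdot\omega$.

(c) If $\ch$ has \D{\alpha} for all $\alpha$, it has (St) and (Q) by
(b) and Corollary~\ref{c:finite}. If it has (St) and (Q), it is
Nash-Williams by Lemma~\ref{l:blocks} and \eqref{e:hom}. If it is
Nash-Williams, then Lemma~\ref{l:compare} with one-point blocks gives
$M\in\ch\cap[X]$ such that $\cs_\alpha[M]\subseteq\cf$ or
$\cf[M]\subseteq\cs_\alpha$. This implies \D{\alpha}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
We use the Schreier hierarchy with its lowest level removed. Put
$\cR_0=\{\emptyset\}$, $\cR_1=\cs_0$ and
$\cR_{\beta+1}=\cs_1\circ\cR_\beta$ for $\beta\geq1$. For limit $\beta$
put $\cR_\beta=\bigcup_n\{E\in\cR_{\beta_n}:n\leq E\}$, with the
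sequence $(\beta_n)$ that defines $\cs_\beta$. These families are
regular. Since
$(\cs_1\circ\cR_\beta)\circ\cs_1\subseteq\cs_1\circ(\cR_\beta\circ\cs_1)$,
induction gives $\cR_\beta\circ\cs_1\subseteq\cs_\beta$. Induction and
Lemma~\ref{l:rank}(i),(iv) give $\rho(\cR_{1+\alpha})\geq\omega^\alpha$.
Write $\cR=\cR_{1+\alpha}$. For finite $\alpha$ we have
$\cR=\cs_\alpha$, and for infinite $\alpha$ we have
$\cR\subseteq\cR\circ\cs_1\subseteq\cs_\alpha$. In all cases,
\[
\cR\subseteq\cs_\alpha,\qquad\cR\circ\cs_1\subseteq\cs_{1+\alpha},
\qquad\rho(\cR)=\omega^\alpha.
\]

The sets $Y$ for which $\{i:\bar m_i\in Y\}$ has positive upper
density form a coideal. Let $\cu\ni\bar M$ be an ultrafilter contained
in it. Let $c$ be the coloring of Lemma~\ref{l:compare} for $\cf$ and
$\cR$, and put $\tau=c_\cu$. Suppose that the blocks
$A_1,\dots,A_{k-1}$ have been chosen, and let $m=\max A_{k-1}$ (or
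$m=0$ if $k=1$). The set
\[
Y=(\bar M\setminus[1,m])\cap\bigcap_{s\subseteq[1,m]}X_s^\tau
\]
belongs to $\cu$. As $h(n)/n\to0$, there is $n\geq k$ such that
$Y\cap\{\bar m_1,\dots,\bar m_n\}$ has at least $2h(n)$ elements. Let
$A_k$ consist of the largest $h(n)$ of them. Then $A_k\in\cs_1$.

The union $M$ of the blocks has the required size, and the blocks are
adapted to $(X_s^\tau)$. By \eqref{e:hom} and Lemma~\ref{l:compare}
there are two cases.

Suppose that every transversal in $\cR$ belongs to $\cf$. Take an
infinite transversal $L=(l_i)$, and take $N=(n_i)$ with
$\cs_\alpha(N)\subseteq\cR$ by Lemma~\ref{l:rank}(ii). Then
$\cs_\alpha((l_{n_i})_i)\subseteq\cR(L)\subseteq\cR[L]\subseteq\cf$,
which is the first alternative.

Otherwise every transversal in $\cf$ belongs to
$\cR\subseteq\cs_\alpha$. Cutting a member of $\cf[M]$ along the
blocks then shows that
$\cf[M]\subseteq\cR\circ\cs_1\subseteq\cs_{1+\alpha}$.
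\end{proof}

\begin{proof}[Proof of Theorem~\ref{borelthm}]
(a) Clearly (i) implies (ii). Assume (ii) with $\alpha=\gamma+1$. Then
Proposition~\ref{p:converse} applies to every coloring of the front
$[\N]^2$, and this gives (BW) as in the proof of
Proposition~\ref{p:stab}. So (ii) implies (iii). By
Proposition~\ref{p:stab}, (iii) is equivalent to (iv) and to (St).
Finally, (St) implies (i) by Theorem~\ref{bigthm}.

(b) If $\ci$ is nowhere tall, then \D{\alpha} for every $\alpha$
follows by applying Judd's theorem inside a set $L\subseteq X$ with
$[L]\subseteq\ch$. By Corollary~\ref{c:finite} it remains to prove that
\begin{equation}\label{e:tall}
\text{if $\ci$ is Borel and $\ci^+$ has (BW) and (Q), then $\ci$ is
nowhere tall.}
\end{equation}
We use a theorem of Louveau~\cite{lo} (see also
\cite[Chapter~7]{to}). For every ultrafilter $\cu$ and every Borel set
$\mathcal X\subseteq[\N]$ there are sets $X_s\in\cu$,
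$s\in[\N]^{<\omega}$, such that
\[
\mathcal T=\{(l_i)\in[\N]:l_{k+1}\in X_{\{l_1,\dots,l_k\}}
\text{ for all }k\geq0\}
\]
is either contained in $\mathcal X$ or disjoint from it.

Let $X\in\ch$. By Lemma~\ref{l:key} some ultrafilter $\cu\ni X$ is good
for $\ch$. Apply Louveau's theorem with $\mathcal X=\ch$. The sets
$X_s$ have a pseudo-intersection in $\ch\cap[X]$. By
Lemma~\ref{l:blocks} and (Q) there is $L\in\ch\cap[X]$ which is a
transversal of a block sequence adapted to $(X_s)$. Then
$[L]\subseteq\mathcal T$. Since $L\in\ch$, we get
$[L]\subseteq\mathcal T\subseteq\ch$.
\end{proof}

\begin{rem}
The next three examples, with $\bar M=\N$, show that
Theorem~\ref{mainthm} is optimal. For $\alpha\geq1$ the family
$\cs_\alpha(M)$ contains all three-element subsets of a tail of $M$.
So a family containing no $[M]^3$, $M\in[\N]$, never satisfies the
first alternative. Lopez-Abad, Ruiz and Tradacete~\cite{lrt} have a
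different construction, of a family which is small on a subset of
every infinite set but large on averages.
\end{rem}

\begin{expl}\label{x:density}
For every $\beta<\omega_1$ there is a hereditary $\cf$ containing no
$[M]^3$ such that $\rho(\cf[M])\geq\beta$ whenever $M$ has positive
upper Banach density $d^*(M)$. Taking $\beta>\omega^\delta$ rules out
$\cf[M](N)\subseteq\cs_\delta$ for all such $M$ and all $N$, however
large the given $\delta<\omega_1$ is.

Fix injections $j:\beta\to\N$ and $p:\N\times\N\to\N$. For $x\in\N$
and $\eta<\beta$, let $C(x,\eta)$ be the set of integers whose binary
digits in the places $p(x,1),\dots,p(x,j(\eta))$ are $0,\dots,0,1$.
For fixed $x$ these sets are disjoint. For fixed $\eta$, the
complement of the union of $m$ of them is periodic, with density
$(1-2^{-j(\eta)})^m$. Since $d^*$ is subadditive,
\begin{equation}\label{e:indep}
d^*(Y)>0\ \Longrightarrow\ d^*(Y\cap C(x,\eta))>0
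\text{ for all but finitely many }x.
\end{equation}

Let $\cf$ consist of the sets $\{x_1<\dots<x_k\}$ for which there are
ordinals $\beta>\eta_1>\dots>\eta_{k-1}$ with $x_l\in C(x_i,\eta_i)$
whenever $i<l\leq k$. It is hereditary. If $[M]^3\subseteq\cf$ with
$M=(m_i)$, then the unique ordinals $\eta_i$ with
$m_{i+1}\in C(m_i,\eta_i)$ decrease strictly, which is impossible. In
particular $\cf$ is closed.

Let $d^*(M)>0$. Suppose that $E=\{x_1<\dots<x_k\}\in\cf[M]$, with
witnesses extended to $\beta=\eta_0>\eta_1>\dots>\eta_k$, and that
$Y=M\cap\bigcap_{i\leq k}C(x_i,\eta_i)$ has $d^*(Y)>0$. For each
$\eta<\eta_k$, \eqref{e:indep} gives $x\in Y$ with $x>E$ and
$d^*(Y\cap C(x,\eta))>0$. Then $E\cup\{x\}$ satisfies the same
assumptions with $\eta_{k+1}=\eta$. Induction on $\eta_k$ therefore
gives $\rho_{\cf[M]}(E)\geq\eta_k$. The case $k=0$ is our assertion.
\end{expl}

\begin{expl}
Let $h\to\infty$ and $\beta<\omega_1$. Split $\N$ into intervals
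$J_1<J_2<\cdots$ with $h(\max J_{k+1})>\max J_k$. With $\cf$ as in
Example~\ref{x:density}, let $\cf'$ consist of the transversals $E$
for which $\{k:E\cap J_k\neq\emptyset\}\in\cf$. Then $\cf'$ is
hereditary and contains no $[M]^3$. If $|M\cap[1,n]|\geq h(n)$ for all
large $n$, then $M$ meets all but finitely many $J_k$. Hence
$\rho(\cf'[M])\geq\beta$.
\end{expl}

\begin{expl}
Let $1\leq\alpha<\omega$ and $h\to\infty$. Split $\N$ into intervals
so long that only $o(h(n))$ of them meet $[1,n]$. Apply
Lemma~\ref{l:finite} to the family of subsets of single intervals. The
resulting $\cf$ contains no $\cs_\alpha(M)$. If
$\cf[M](N)\subseteq\cs_\alpha$ for some $N$, then $M$ meets the
intervals in sets of bounded size, and so $|M\cap[1,n]|=o(h(n))$.
\end{expl}

\section{Application}\label{sec:app}

In this section we apply the results above to questions on ideals. An
ideal $\ci$ is \emph{Ramsey} if every coloring of the pairs of a set
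in $\ci^+$ with two colors has a homogeneous set in $\ci^+$. It is
known that $\ci^+$ then has (Q) and (BW) (see~\cite{cdu}). For (Q),
color a pair according to whether it lies in a single block. For (BW),
given $f:\N\to2^{\N}$, color $m<n$ according to whether
$f(m)\leq f(n)$ lexicographically, and note that monotone sequences
converge.

Tall Ramsey ideals cannot be $F_\sigma$ or analytic P-ideals, but they
can be coanalytic~\cite{hmtu}. Cano, Di Prisco and
Uzc\'ategui-Aylwin~\cite{cdu} showed that a tall analytic ideal cannot
satisfy the ideal version of Galvin's lemma. Pelayo G\'omez~\cite{pg}
found several necessary conditions for a tall Borel Ramsey ideal.

Let $\mathrm{conv}$ be the ideal on $\mathbf Q\cap[0,1]$ generated by
the convergent sequences. We write
$\mathrm{conv}\leq_K\ci|X$ if there is $f:X\to\mathbf Q\cap[0,1]$ with
$f^{-1}(A)\in\ci$ for all $A\in\mathrm{conv}$.

\begin{cor}\label{c:app}
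Let $\ci$ be a Borel ideal.
\begin{enumerate}
\item[(a)] $\ci$ is Ramsey if and only if it is nowhere tall. In
particular, no tall Borel ideal is Ramsey.
\item[(b)] Either $\mathrm{conv}\leq_K\ci|X$ for some $X\in\ci^+$, or
$\ci$ is contained in an $F_\sigma$ ideal.
\end{enumerate}
\end{cor}

\begin{proof}
One direction of (a) is \eqref{e:tall}, and the other follows from
Ramsey's theorem. In (b), if $\ci^+$ has (BW) we apply
Proposition~\ref{p:stab}. Otherwise some sequence $(x_n)_{n\in X}$ in
$[0,1]$, with $X\in\ci^+$, has no convergent subsequence indexed by a
set in $\ci^+$. Choose distinct rationals $f(n)\in[0,1]$ with
$f(n)-x_n\to0$. Then $f$ witnesses $\mathrm{conv}\leq_K\ci|X$.
\end{proof}

Part (b) answers the question from~\cite{h17} mentioned in the
introduction. Kwela~\cite{kw} showed that the statement is false if
one insists on $X=\N$.

Our last example shows that ``Borel'' cannot be replaced by
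``coanalytic'' in Theorem~\ref{borelthm}(a) or
Proposition~\ref{p:stab}. It also separates Ramsey ideals from
Nash-Williams ideals, a problem left open in~\cite{cdu}. The front
used in it is a barrier, as the definition there requires.

\begin{thm}
There is a tall coanalytic Ramsey ideal whose coideal is not
Nash-Williams. This coideal has \textup{(BW)}, but it fails \D{\alpha}
for some infinite $\alpha$.
\end{thm}

\begin{proof}
Let $\sigma$ be the shift on $Z=\{0,1\}^{\N}$, and let $x_0\in Z$ have
dense orbit. Call $X\in[\N]$ \emph{$k$-rich} $(k\geq0)$ if there are
$x_1,\dots,x_k\in Z$ such that $\sigma^nx_i\to x_{i+1}$ along $X$ for
$0\leq i<k$, and $\{\sigma^nx_k:n\in X\}$ is somewhere dense. The set
$\N$ is $0$-rich. If a $k$-rich set is split into two parts, one of
them is $k$-rich. So the sets which contain a $k$-rich set for some
$k$ form a coideal $\ch$, and it is analytic.

We show that the corresponding ideal is Ramsey. Let $X$ be $k$-rich
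and let $d:[X]^2\to\{0,1\}$. Write $O(Y)=\{\sigma^nx_k:n\in Y\}$, and
let $(W_j)$ list the cylinders of $Z$. Start with $X_1=X$ and a
cylinder $V_1$ in which $O(X_1)$ is dense. Suppose that $O(X_j)$ is
dense in the cylinder $V_j$. Choose $n_j\in X_j$ with
$\sigma^{n_j}x_k\in V_j$, so large that $\sigma^{n_j}(V_j)=Z$. Then
$V_j\cap\sigma^{-n_j}(W_j)$ is open and nonempty. For some color
$\varepsilon_j$ the set
\[
X_{j+1}=\{n\in X_j:n>n_j,\ d(\{n_j,n\})=\varepsilon_j\}
\]
has $O(X_{j+1})$ dense in a cylinder
$V_{j+1}\subseteq V_j\cap\sigma^{-n_j}(W_j)$ of length at least $j$.
Let $x_{k+1}$ be the point of $\bigcap_jV_j$. Then
$\sigma^{n_j}x_k\to x_{k+1}$ and $\sigma^{n_j}x_{k+1}\in W_j$, so
$\{n_j:j\in\N\}$ is $(k+1)$-rich. Hence so is one of the two
homogeneous sets $\{n_j:\varepsilon_j=\varepsilon\}$.

Now consider the barrier $\cb=\{s:|s|=2\min s+1\}$. For
$u=\{u_1<\dots<u_a\}$ put
\[
\pi(u)=\big(x_0(j+u_1+\dots+u_k)\big)_{1\leq j,k\leq a}.
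\]
Write $s\in\cb$ as $\{a\}\cup u\cup v$ with $a<u<v$ and $|u|=|v|=a$,
and put $c(s)=1$ exactly when $\pi(u)=\pi(v)$. Suppose that $M$ is
infinite and $c$ is constant on $\cb[M]$. By the pigeonhole principle
the constant is $1$. So for $a\in M$ all the $a$-element subsets of
$M\setminus[1,a]$ have the same value of $\pi$. Therefore, for fixed
$j$ and $k$, the digit $x_0(j+n_1+\dots+n_k)$ is the same for all
$n_1<\dots<n_k$ in a tail of $M$. If $Y\subseteq M$ were $k$-rich,
then, with limits taken along $Y$,
\[
(\sigma^nx_k)(j)=\lim_{n_1}\cdots\lim_{n_k}x_0(j+n+n_1+\dots+n_k)
\]
would be constant for large $n\in Y$. Thus $\sigma^nx_k$ would converge
along $Y$, and its range would be nowhere dense. Hence $M\notin\ch$.

So $\ch$ is not Nash-Williams. By Nash-Williams' theorem~\cite{nw}
every infinite set contains such an $M$, so the ideal is tall. Since
$\ch$ has (BW) and (Q), Theorem~\ref{bigthm} shows that it fails (St),
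and hence fails \D{\alpha} for some infinite $\alpha$.
\end{proof}

The proof of Lemma~\ref{l:key} uses that both $\ci$ and $\ci^+$ are
analytic. We do not know whether Theorem~\ref{borelthm} and
Corollary~\ref{c:app} hold for all analytic ideals.

\end{document}
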